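\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\normalfont\scshape Theorem}[section]
\newtheorem{lemma}[theorem]{\normalfont\scshape Lemma}
\newtheorem{claim}[theorem]{\normalfont\scshape Claim}
\newtheorem{proposition}[theorem]{\normalfont\scshape Proposition}
\newtheorem{corollary}[theorem]{\normalfont\scshape Corollary}

\newcommand{\pf}{\noindent\textsc{Proof}\ }
\newcommand{\fin}{\hspace{0.2in}\rule{6pt}{6pt}\medskip}
\newcommand{\defn}{\medskip\noindent\textsc{Definition}.\ }
\newcommand{\rem}{\medskip\noindent\textsc{Remark}.\ }
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Laa}{L(\mathrm{aa})}
\newcommand{\rest}{\mathord{\restriction}}
\newcommand{\se}{\subseteq}
\newcommand{\ini}{\sqsubseteq}

\title{Compact Logics with Interpolation\\ Are First Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Preliminaries}

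First order logic can be strengthened a great deal without losing the
compactness theorem. Shelah \cite{Sh75} showed this for the cofinality
quantifiers. Mekler and Shelah \cite{MeSh} proved in ZFC that one may
even quantify over isomorphisms between definable ordered fields, and
Boolean algebras were treated later in \cite{Sh482}. Behind these
constructions lies the hope of finding a stronger logic which keeps the
basic model theory of first order logic. The main test question has been
whether compactness can be kept together with Craig's interpolation
theorem. In this paper we show, in ZFC, that it cannot.

\begin{theorem}
\label{main}
If a logic is compact and has interpolation, then each of its sentences
is equivalent to a first order sentence.
\end{theorem}

The question goes back to Friedman's list \cite{Fr}, and is studied in
\cite{Mu81} as Friedman's fourth problem. In the form answered here it is
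Question 1.2(2) of \cite{Sh12}. Lindstr\"om's theorem \cite{Li} reaches
the same conclusion from compactness and the downward
L\"owenheim--Skolem property. Theorem~\ref{main} has no hypothesis on the
size of models or on the number of sentences.

Earlier work pointed in both directions. Interpolation was known to fail
for many individual logics \cite{MS81}. Makowsky and Shelah
\cite{MS79,MS83} and Mundici \cite{Mu81,Mu82} found strong restrictions on
a hypothetical compact logic with interpolation, including, under extra
hypotheses, restrictions on its power to distinguish countable structures
(see \cite[Chapters XVIII and XIX]{BF}). On the other hand, there are
compact proper extensions of first order logic with $\Delta$-interpolation
\cite{MSS}, and with Beth's definability property \cite{Sh85}. Shelah also
showed that every valid implication of the cofinality logic
$L(Q^{\rm cf}_\omega)$ has an interpolant in stationary logic $\Laa$, which
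is countably compact (see \cite{Va}). Finally, from two strongly compact
cardinals, Hodges and Shelah \cite{HS} obtained a countably compact logic
with interpolation which contains the quantifier ``there are at least
$\kappa$ many'', $\kappa$ being the smaller of the two. We will see that
the cardinality quantifier in their example is unavoidable. To state this
we need some definitions.

Vocabularies are relational and have one sort; functions and constants are
represented by their graphs. Structures are non-empty. A {\em logic} $L$
assigns to every vocabulary $\tau$ a class $L(\tau)$ of sentences,
increasing with $\tau$. It has a satisfaction relation which respects
isomorphisms, reducts and the renaming of symbols. We require that $L$
contain first order logic and be closed under negation, conjunction and
{\em relativization}. The last means that for $\phi \in L(\tau)$ and a new
unary predicate $P$ there is $\phi^P \in L(\tau\cup\{P\})$ which, when $P$
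is non-empty, says that $\phi$ holds in the substructure with universe $P$.

The logic is {\em $\lambda$-compact} if every finitely satisfiable set of
at most $\lambda$ sentences has a model. It is {\em countably compact} if
this holds for $\lambda=\aleph_0$, and {\em compact} if it holds for all
$\lambda$. An {\em interpolant} for an implication $\phi\models\psi$, where
$\phi\in L(\tau_1)$ and $\psi\in L(\tau_2)$, is a sentence $\theta$ of
vocabulary $\tau_1\cap\tau_2$ with $\phi\models\theta$ and
$\theta\models\psi$. The logic {\em has interpolation} if all its valid
implications have interpolants in it. A sentence is {\em finitary} if its
truth depends only on the reduct to some fixed finite vocabulary.

In the absence of compactness we will use one more closure property. Let
$\tau$ be finite. Take a unary predicate $I$, a binary predicate $D$, and
for each $R\in\tau$ a predicate $R^+$ with one more place. Each $i\in I$
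then has a {\em fibre}, the $\tau$-structure on $\{x: D(i,x)\}$ with the
relations $R^+(i,\ldots)$. We say $L$ {\em allows parameters} if, for every
such $\tau$ and $\phi\in L(\tau)$, some sentence of $L$ says that all the
fibres are non-empty and satisfy $\phi$. The regular logics of
\cite[Chapter II]{BF} allow parameters. In particular so does every
extension of first order logic by Lindstr\"om quantifiers.

A class of $\tau$-structures is {\em projective} in $L$ if there is a
sentence $\psi$, in a larger vocabulary with a unary predicate $U$, such
that the class consists of the $\tau$-structures induced on $U$ by the
models of $\psi$ with $U\neq\emptyset$. Say that $L$ {\em detects} an
infinite cardinal $\kappa$ if, in the empty vocabulary, the class of sets
of size $<\kappa$ and the class of sets of size $\geq\kappa$ are both
projective in $L$. In the usual terminology, the quantifier ``there are at
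least $\kappa$ many'' is definable in $\Delta(L)$. Let $\kappa(L)$ be the
least cardinal detected by $L$, or $\infty$ if there is none.

\begin{theorem}
\label{card}
Suppose that $L$ has interpolation, and that $L$ allows parameters or is
countably compact. Then either $L$ detects $\aleph_0$, or every finitary
sentence of $L$ agrees with some first order sentence on all structures of
size less than $\kappa(L)$.
\end{theorem}

Thus a logic with interpolation can go beyond first order logic only by
distinguishing cardinalities. For instance, a countably compact logic with
interpolation is first order on countable structures. We also answer a
question from \cite{Va}, which asks for a logic with interpolation between
$L(Q^{\rm cf}_\omega)$ and $\Laa$.

\begin{theorem}
\label{aa}
If a sublogic of $\Laa$ has interpolation, then each of its sentences is
equivalent to a first order sentence.
\end{theorem}

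The common source of these results is Theorem~\ref{tech}.
Theorem~\ref{main} is deduced from it in Section 5, in a stronger form, and
Theorems \ref{card} and \ref{aa} in Section 6. We do not settle Feferman's
question whether some countably compact logic with interpolation contains
the quantifier ``there are uncountably many''.

\subsection{Outline of Proof}

Suppose that $\phi$ is finitary and not first order. For every finite $N$
there are a model of $\phi$ and a model of $\neg\phi$ for which the second
player wins the Ehrenfeucht--Fra\"\i ss\'e game of length $N$. Let $V$ be
the set of possible moves of the first player, and let $\Tr(V,N)$ be the
tree of sequences of at most $N$ moves. The tree remembers nothing about
the two models except their size. Call a chain in the tree {\em hitting} if
it agrees with every leaf in at least one coordinate. A hitting chain would
contain every move, so the winning strategy would turn it into an
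isomorphism. This gives a valid implication. Its interpolant $\theta$ is
true in these trees and false in every structure with a hitting chain.

Next we shrink $V$. A compact logic cannot tell an infinite pure set from a
large finite one. We need this uniformly: there is a finite $n$, depending
only on $\theta$, such that an infinite pure set can be replaced by an
$n$-element set whatever structure surrounds it. This is proved in Section
3 from the fact that the cardinals are well ordered. Replacing $V$ by $n$
one coordinate at a time, we find that $\theta$ holds in $\Tr(n,N)$ for
every finite $N$. So it holds in $\Tr(n,N)$ for some non-standard $N$ in
some model of arithmetic.

We have no control over this model, and we need none. In Section 2 we show
that in {\em every} model of arithmetic, if $n$ is standard and $N$ is not,
then $\Tr(n,N)$ has an external hitting chain. This contradicts the choice
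of $\theta$.

\section{Unbounded Chains}

Throughout this section $M$ is a non-standard model of Peano arithmetic.
Sets, sequences and functions which are coded by elements of $M$ are called
{\em pseudofinite}. A {\em pseudofinite tree} is a non-empty pseudofinite
set of sequences which is closed under initial segments. It is ordered by
the initial segment relation $\ini$, and $|t|$ is the length of the node
$t$. A {\em chain} is any linearly ordered set of nodes. It need not be
definable in $M$.

The first two lemmas are essentially known. Symmetric cuts in models of
arithmetic, and their relation to unbounded chains, are studied in
\cite{Sh04} and \cite{MaSh}. We include direct proofs. The first adapts an
argument of Kuhlmann, Kuhlmann and Shelah \cite{KKS}. By an {\em interval}
we mean a set $[a,b]\se M$ with $a\leq b$.

\begin{lemma}
\label{intervals}
If $k\in M$ is non-standard, there is a strictly decreasing sequence of
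subintervals of $[0,k]$, indexed by an ordinal, whose intersection is
empty.
\end{lemma}

\pf Assume there is no such sequence. Choose non-standard $k_i$ for
$i<\omega$ with $k_0=k$ and $2^{k_{i+1}}+2\leq k_i$. By recursion on the
ordinal $\alpha$ we choose $x^i_\alpha\in M$, for all $i<\omega$ at once.
We write
\[
r^i_\alpha = 2^{\,k_{i+1}-x^{i+1}_\alpha},\qquad
I^i_\alpha=[x^i_\alpha,\ x^i_\alpha+r^i_\alpha],
\]
and we require:
\begin{trivlist}
\item[(a)] $x^i_\alpha\leq 2^{k_{i+1}}$;
\item[(b)] if $\beta<\alpha$ then $x^i_\beta<x^i_\alpha$ and
$I^i_\alpha\se I^i_\beta$.
\end{trivlist}
Clause (a) for $i+1$ gives $x^{i+1}_\alpha\leq k_{i+1}-2$. So
$r^i_\alpha$ is defined and is at least $4$.

Put $x^i_0=0$. Then $I^i_0=[0,2^{k_{i+1}}]\se[0,k]$. At a successor put
$x^i_{\beta+1}=x^i_\beta+1$. This number lies in $I^i_\beta\se I^i_0$, so
(a) holds. Also $r^i_{\beta+1}=r^i_\beta/2$, and (b) follows.

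If $\alpha$ is a limit, our assumption lets us choose
$x^i_\alpha\in\bigcap_{\beta<\alpha}I^i_\beta$ for each $i$. Again (a)
holds. Let $\beta<\alpha$. For every $i$ we have
$x^i_\alpha\geq x^i_{\beta+2}=x^i_\beta+2$, and so for every $i$ we have
$r^i_\alpha\leq r^i_\beta/4$. As $x^i_\alpha\in I^i_{\beta+1}$,
\[
x^i_\alpha+r^i_\alpha\ \leq\ x^i_\beta+1+r^i_\beta/2+r^i_\beta/4
\ \leq\ x^i_\beta+r^i_\beta .
\]
This proves (b). The recursion therefore continues through all the
ordinals, and $\alpha\mapsto x^0_\alpha$ maps them one-to-one into the set
$M$, which is absurd. \fin

\begin{lemma}
\label{unbounded}
If $K\in M$ is non-standard, there is a pseudofinite tree with at most $K$
nodes which contains a chain with no upper bound.
\end{lemma}

\pf For $k\in M$ consider the tree $T$ of pseudofinite strictly decreasing
sequences of subintervals of $[0,k]$. Its size is standard when $k$ is. By
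overspill we can fix a non-standard $k$ for which $T$ has at most $K$
nodes. Let $(I_\alpha:\alpha<\delta)$ be given by Lemma~\ref{intervals},
and suppose that every chain in $T$ has an upper bound.

We choose increasing nodes $t_\alpha\in T$, for $\alpha<\delta$, so that
the last entry of $t_\alpha$ is $I_\alpha$. At stage $\alpha$ take an upper
bound of the earlier nodes. Keep the initial segment consisting of the
entries which properly contain $I_\alpha$, and append $I_\alpha$. If
$\beta<\alpha$ then every entry of $t_\beta$ properly contains $I_\alpha$,
so the new node extends $t_\beta$.

Now take an upper bound of all the $t_\alpha$. Its last entry is a
non-empty interval contained in every $I_\alpha$, a contradiction. \fin

An unbounded chain differs from every leaf. The next proposition converts
it into a chain which agrees somewhere with every leaf. The final step
follows the familiar proof that the infinite branches of a recursive tree
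of bounded width are recursive.

\begin{proposition}
\label{hit}
Let $n\geq2$ be standard and let $N\in M$ be non-standard. There is a chain
$C$ of pseudofinite sequences, with lengths at most $N$ and entries less
than $n$, which has the following property. For every pseudofinite sequence
$a$ of length $N$ with entries less than $n$, there are $c\in C$ and
$i<|c|$ such that $c(i)=a(i)$.
\end{proposition}

\pf Choose a non-standard $K$ with $Kn^K\leq N$. Let $T$ be a pseudofinite
tree with at most $K$ nodes and let $B\se T$ be a chain with no upper
bound. Inside $M$, list all the functions from $T$ to $\{0,\ldots,n-1\}$ as
$(h_e:e<H)$, where $H\leq n^K$. For $t\in T$ let $c_t$ be the sequence of
length $(|t|+1)H$ given by
\[
c_t(\ell H+e)=h_e(t\rest\ell)\qquad(\ell\leq|t|,\ e<H).
\]
Since $|t|<K$, its length is at most $N$. If $s\ini t$ then $c_s\ini c_t$.
So $C=\{c_t:t\in B\}$ is a chain.

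Suppose that $a$ is a counterexample for this $C$. Let
\[
T'=\{t\in T: c_t(i)\neq a(i)\mbox{ for all }i<|c_t|\}.
\]
This is a pseudofinite tree, and $B\se T'$.

\begin{claim}
$T'$ does not have $n$ distinct nodes of the same length.
\end{claim}

\pf (of the claim) Let $s_0,\ldots,s_{n-1}$ be distinct nodes of $T$ of
length $\ell$. There is $e<H$ with $h_e(s_p)=p$ for all $p<n$. For
$p=a(\ell H+e)$ the sequences $c_{s_p}$ and $a$ agree at $\ell H+e$. Hence
$s_p\notin T'$, and the claim is proved.

\medskip

We now choose $t_p\in B$ and $u_p\in T'$ for $p<n$. Start with any
$t_0\in B$. Given $t_p$, let $u_p$ be an extension of $t_p$ in $T'$ of the
greatest possible length. It exists because $T'$ is pseudofinite. As $u_p$
is not an upper bound of $B$, there is $t_{p+1}\in B$ with
$t_{p+1}\not\ini u_p$. Since $B$ is a chain, $t_{p+1}$ extends $t_p$.

Put $\ell=|t_{n-1}|$. The node $t_{n-1}$ lies in $T'$ and extends each
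$t_p$, so $|u_p|\geq\ell$ for all $p<n$. If $p<q<n$, then $u_q\rest\ell$
extends $t_{p+1}$ and $u_p\rest\ell$ does not. So the $u_p\rest\ell$ are
$n$ distinct nodes of $T'$ of length $\ell$, contrary to the claim. \fin

\section{Changing the Size of a Set}

We begin with two simple facts about detection.

\begin{lemma}
\label{spill}
Let $L$ be a logic.
\begin{trivlist}
\item[(i)] Suppose $L$ does not detect $\aleph_0$. If a sentence has models
in which the predicate $U$ has arbitrarily large finite size, then it has a
model in which $U$ is infinite.
\item[(ii)] If $\lambda$ is infinite and $L$ is $\lambda$-compact, then
$\kappa(L)>\lambda$.
\end{trivlist}
\end{lemma}

\pf (i) The class of infinite sets is projective in first order logic. If
$\psi$ were a counterexample, then $\psi\wedge(U'\se U)$, with a new
predicate $U'$, would show that the class of finite sets is projective too.

(ii) Suppose $\psi$ and $U$ show that the sets of size less than the
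infinite cardinal $\kappa$ form a projective class. Add $\lambda$ new unary
predicates, and sentences saying that they are distinct singletons
contained in $U$. The resulting theory is finitely satisfiable. It has a
model, so $\lambda<\kappa$. \fin

For the rest of this section we assume:
\begin{trivlist}
\item[$(*)$] $L$ does not detect $\aleph_0$, and $L$ allows parameters or
is countably compact.
\end{trivlist}
By Lemma~\ref{spill}(ii), every countably compact logic satisfies $(*)$.
Fix a vocabulary $\sigma$ consisting of two binary predicates, and a
sentence $\theta\in L(\sigma)$.

\defn A {\em frame} $S$ consists of a non-empty set $D$, a partition
$D=D_0\cup D_1$, and two binary relations $R^=$ and $R^{\neq}$ on $D$ for
each $R\in\sigma$. For a non-empty set $X$ we define a $\sigma$-structure
$S[X]$. Its universe is the disjoint union of $D_0$ and $D_1\times X$.
Write $\bar u=u$ for $u\in D_0$, and $\bar u=d$ for $u=(d,x)$. If $u$ and
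$v$ both lie in $D_1\times X$ and have the same second coordinate, then
$R(u,v)$ means $R^=(\bar u,\bar v)$. In all other cases it means
$R^{\neq}(\bar u,\bar v)$.

\medskip

For a fixed frame, the isomorphism type of $S[X]$ depends only on $|X|$.
In what follows cardinals may be finite.

\defn A pair of cardinals $(\lambda,\mu)$, with $0<\lambda<\mu$, is
{\em critical} if there is a frame $S$ such that exactly one of
$S[\lambda]$ and $S[\mu]$ satisfies $\theta$. A {\em ladder} of length $m$
is a sequence of critical pairs with
\[
\lambda_1<\mu_1\leq\lambda_2<\mu_2\leq\cdots\leq\lambda_m<\mu_m .
\]
Different pairs in a ladder may come from different frames.

\medskip

There is a sentence $\gamma$ of $L$, in a finite vocabulary with unary
predicates $U$ and $W$, such that the pairs $(|U|,|W|)$ occurring in models
of $\gamma$ are exactly the critical pairs. Its vocabulary has predicates
for a frame $S$, for two sets $P_0,P_1$ each carrying its own copy of
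$\sigma$, and for maps
\[
D_0\sqcup(D_1\times U)\to P_0,\qquad D_0\sqcup(D_1\times W)\to P_1 .
\]
The first order part of $\gamma$ says that $S$ is a frame, that
$\emptyset\neq U\se W$, and that the maps are isomorphisms from $S[U]$ and
$S[W]$ onto the structures on $P_0$ and $P_1$. The rest of $\gamma$ uses
renaming and relativization to say that $\theta$ holds in exactly one of
these two structures.

The idea of the next lemma is the usual reason why the equicardinality
quantifier is not compact.

\begin{lemma}
\label{ladder}
There is a finite bound on the lengths of ladders.
\end{lemma}

\pf Suppose there are ladders of every finite length. We produce an
infinite descending sequence of cardinals.

First let $L$ be countably compact. For each $i<\omega$ take a copy of
$\gamma$ in new symbols, relativized to a new non-empty predicate which
contains the copies $U_i$ and $W_i$ of $U$ and $W$. Add sentences saying
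that a new relation $g_i$ is an injection of $W_{i+1}$ into $U_i$. Any
finite part of this theory has a model, obtained from a ladder read
backwards. In a model of the whole theory we have
$|U_0|\geq|W_1|>|U_1|\geq|W_2|>\cdots$.

Now let $L$ allow parameters. A single sentence says the following:
\begin{trivlist}
\item[(a)] $(I,<)$ is a linear order with a last element, in which each
element that is not least has an immediate predecessor;
\item[(b)] the fibre over each $i\in I$ is a model of $\gamma$, with
predicates $U_i$ and $W_i$;
\item[(c)] for $i<j$ in $I$, the relation $g(i,j,\cdot,\cdot)$ is an
injection of $W_i$ into $U_j$.
\end{trivlist}
Ladders give models in which $I$ has any positive finite size. By
Lemma~\ref{spill}(i) there is a model with $I$ infinite. By (a), $I$
contains a sequence $i_0>i_1>\cdots$, and then
$|U_{i_0}|>|U_{i_1}|>\cdots$. \fin

\begin{proposition}
\label{threshold}
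There is a finite $n\geq2$ such that, for every frame $S$ and every
cardinal $\mu$ with $n\leq\mu<\kappa(L)$, the sentence $\theta$ holds in
$S[\mu]$ if and only if it holds in $S[n]$.
\end{proposition}

\pf Call a cardinal $\kappa$ a {\em jump} if there is $\lambda_0$, with
$0<\lambda_0<\kappa$, such that $(\lambda,\kappa)$ is critical whenever
$\lambda_0\leq\lambda<\kappa$.

If $(\lambda,\mu)$ is critical then there is a jump $\kappa$ with
$\lambda<\kappa\leq\mu$. Indeed, take a frame $S$ for this pair, and let
$\kappa>\lambda$ be least such that $S[\kappa]$ and $S[\lambda]$ disagree
about $\theta$. In the other direction, any jumps
$\kappa_1<\cdots<\kappa_m$ give a ladder with $\mu_i=\kappa_i$, and in it
each $\lambda_i$ may be taken as large as we wish below $\kappa_i$. So by
Lemma~\ref{ladder} there are only finitely many jumps. Let
$\kappa_1<\cdots<\kappa_m$ be all of them.

\begin{claim}
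$L$ detects every infinite jump.
\end{claim}

\pf (of the claim) In any ladder of length $m$ the intervals
$(\lambda_i,\mu_i]$ are disjoint, and each contains a jump. Therefore
$\lambda_i<\kappa_i\leq\mu_i$ for all $i$. Together with the preceding
paragraph, this shows that for a non-empty set $X$:
\begin{trivlist}
\item[] $|X|<\kappa_i$ if and only if $|X|\leq\lambda_i$ for some ladder of
length $m$;
\item[] $|X|\geq\kappa_i$ if and only if $|X|\geq\mu_i$ for some ladder of
length $m$.
\end{trivlist}
Ladders of length $m$ are described by one sentence, made of $m$
relativized copies of $\gamma$ and injections of each $W_j$ into $U_{j+1}$.
Add a predicate $X$ and an injection of $X$ into $U_i$, or of $W_i$ into
$X$. This shows that both classes are projective, and proves the claim.

\medskip

Choose $n\geq2$ above all the finite jumps. By the claim there is no jump
$\kappa$ with $n<\kappa<\kappa(L)$. So $(n,\mu)$ is not critical when
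$n<\mu<\kappa(L)$. \fin

\section{The Trees}

From now on $\sigma=\{\ini,E\}$.

\defn Let $N\geq1$ be finite and let $X_0,\ldots,X_{N-1}$ be non-empty
sets. The $\sigma$-structure $\Tr(X_0,\ldots,X_{N-1})$ consists of the
non-empty sequences $t$ of length at most $N$ with $t(i)\in X_i$ for all
$i<|t|$. The relation $s\ini t$ means that $s$ is an initial segment of
$t$, possibly equal to $t$. The relation $s\,E\,t$ means that $s$ and $t$
have the same length and the same last entry. When every $X_i$ is $V$ we
write $\Tr(V,N)$.

\defn In any $\sigma$-structure, call $a$ a {\em leaf} if $a\ini x$ implies
$x=a$. A subset $B$ is a {\em hitting chain} if any two of its elements are
comparable under $\ini$, and for every leaf $a$ there are $t\in B$ and
$u\ini a$ with $t\,E\,u$. Let $\pi$ be the first order sentence of
vocabulary $\sigma\cup\{B\}$ which says that $B$ is a hitting chain.

\begin{proposition}
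\label{nosep}
Let $L$ satisfy $(*)$ and let $\theta\in L(\sigma)$. Suppose that for every
finite $N\geq 1$ there is an infinite set $V$, of size less than
$\kappa(L)$, such that $\Tr(V,N)\models\theta$. Then some model of $\theta$
has a hitting chain.
\end{proposition}

\pf Let $n$ be given for $\theta$ by Proposition~\ref{threshold}.

\begin{claim}
$\Tr(n,N)\models\theta$ for every finite $N\geq1$.
\end{claim}

\pf (of the claim) Fix $j<N$ and the sets $X_i$ for $i\neq j$. We describe
a frame $S$ such that $S[X_j]\cong\Tr(X_0,\ldots,X_{N-1})$ for every
non-empty $X_j$. Let $D$ be the tree obtained by taking $X_j$ to be a
singleton. Let $D_0$ consist of its nodes of length at most $j$, and $D_1$
of the others. The relations $\ini^=$ and $E^=$ are those of the tree $D$.
Let $s\ini^{\neq}t$ hold when $s\ini t$ and $s\in D_0$. Let
$s\,E^{\neq}\,t$ hold when $s\,E\,t$ and $|s|\neq j+1$. The isomorphism is
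the identity on $D_0$, and sends $(t,x)$ to the result of replacing the
entry $t(j)$ by $x$.

Now take the set $V$ provided for $N$. By the choice of $n$, changing one
factor from $V$ to $n$ does not change the truth value of $\theta$,
whatever the other factors are. After $N$ such changes we have passed from
$\Tr(V,N)$ to $\Tr(n,N)$. This proves the claim.

\medskip

Recall that the theory $\mathrm{ACA}_0$ is finitely axiomatizable, and that
in each of its models the numbers satisfy Peano arithmetic
\cite[VIII.1 and IX.1]{Si}. We write it in a relational vocabulary with one
sort, using a predicate for the numbers. Consider the sentence of $L$ which
says:
\begin{trivlist}
\item[(a)] $\mathrm{ACA}_0$ holds, and $U=\{0,\ldots,N-1\}$ for some number
$N\geq1$;
\item[(b)] $P$ is the set of codes of non-empty sequences of length at most
$N$ with entries less than $n$, and $\ini$ and $E$ are the natural
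relations on $P$;
\item[(c)] $\theta^P$.
\end{trivlist}
By the claim, the standard model of $\mathrm{ACA}_0$ can be expanded to
satisfy this sentence with $U$ of any positive finite size. By
Lemma~\ref{spill}(i) the sentence has a model in which $U$ is infinite. The
numbers of this model form a model $M$ of Peano arithmetic, and $N$ is
non-standard.

Apply Proposition~\ref{hit} to $M$, $n$ and $N$. Let $B$ be the set of
non-empty pseudofinite initial segments of members of the chain $C$. This
is a chain in $(P,\ini,E)$. A leaf $a$ of this structure is a pseudofinite
sequence of length $N$, so $c(i)=a(i)$ for some $c\in C$ and $i<|c|$. Then
$c\rest(i+1)$ lies in $B$ and is $E$-related to $a\rest(i+1)$. Hence $B$ is
a hitting chain in $(P,\ini,E)$, which is a model of $\theta$. \fin

We turn to the implication which will be interpolated. The device of
describing a back-and-forth system by a sentence is due to Lindstr\"om
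\cite{Li}. We index the system by the tree of plays, as in \cite{AS}, and
only the tree will belong to the common vocabulary.

Let $\phi$ be a finitary sentence of some logic. Let $\tau$ be its
vocabulary, and let $\tau_0\se\tau$ be a finite set on which its truth
depends. Take two new copies $\tau'$ and $\tau''$ of $\tau$, unary
predicates $P'$ and $P''$, and a ternary predicate $G$. Write $A'$ for the
$\tau$-structure which $\tau'$ induces on $P'$, and $A''$ for the one which
$\tau''$ induces on $P''$. Put $G_t=\{(x,y):G(t,x,y)\}$. Let $\beta_\phi$
be the sentence, of the same logic as $\phi$, which says:
\begin{enumerate}
\item $P'$ and $P''$ are non-empty, $A'\models\phi$ and
$A''\models\neg\phi$;
\item every $G_t$ is a partial isomorphism from $A'\rest\tau_0$ to
$A''\rest\tau_0$, and $s\ini t$ implies $G_s\se G_t$;
\item for every $x\in P'$ there is a leaf $a$ such that $x$ is in the
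domain of $G_t$ whenever $t\,E\,u$ and $u\ini a$;
\item for every $y\in P''$ there is a leaf $a$ such that $y$ is in the
range of $G_t$ whenever $t\,E\,u$ and $u\ini a$.
\end{enumerate}
Clauses 2--4 are first order. The common vocabulary of $\beta_\phi$ and
$\pi$ is $\sigma$.

\begin{lemma}
$\beta_\phi\models\neg\pi$.
\end{lemma}

\pf Suppose $B$ is a hitting chain in a model of $\beta_\phi$. By clause 2,
$\bigcup_{t\in B}G_t$ is the union of a chain of partial isomorphisms, so
it is a partial isomorphism. By clauses 3 and 4 its domain is $P'$ and its
range is $P''$. Thus $A'\rest\tau_0\cong A''\rest\tau_0$, contrary to
clause 1. \fin

\begin{theorem}
\label{tech}
Let $\phi$ be a finitary sentence of any logic, and let $L$ satisfy $(*)$.
If the implication $\beta_\phi\models\neg\pi$ has an interpolant in $L$,
then $\phi$ agrees with a first order sentence on all structures of size
less than $\kappa(L)$.
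\end{theorem}

\pf Let $\theta\in L(\sigma)$ be an interpolant, and suppose the conclusion
fails. Fix a finite $N\geq1$. Agreement on first order $\tau_0$-sentences
of quantifier rank at most $N$ is an equivalence relation with finitely
many classes, each first order definable. So there are structures
$A'\models\phi$ and $A''\models\neg\phi$, of size less than $\kappa(L)$,
whose $\tau_0$-reducts lie in the same class. Fix a winning strategy for
the second player in the Ehrenfeucht--Fra\"\i ss\'e game of length $N$ on
these reducts.

Since $\kappa(L)>\aleph_0$, there is an infinite set $V$ of size less than
$\kappa(L)$ with a map onto the disjoint union of $A'$ and $A''$. Through
this map each $t\in\Tr(V,N)$ becomes a sequence of moves for the first
player. Let $G_t$ be the partial isomorphism which the strategy produces
against these moves. Then clause 2 holds. Given an element of $A'$ or
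$A''$, choose $v\in V$ which is mapped to it, and let $a$ be the leaf
$(v,\ldots,v)$. If $t\,E\,u$ and $u\ini a$, then the last entry of $t$ is
$v$, so the given element has been played in $t$. This proves clauses 3
and 4.

The tree has $|V|$ nodes, so copies of $A'$ and $A''$ fit inside its
universe. Hence $\Tr(V,N)$ has an expansion to a model of $\beta_\phi$, and
therefore it satisfies $\theta$. As $N$ was arbitrary,
Proposition~\ref{nosep} gives a model of $\theta$ with a hitting chain. But
$\theta\models\neg\pi$. \fin

\section{Compact Logics}

Theorem~\ref{main} is the case $L_0=L$ of the following result. It says
that interpolants cannot be supplied even by passing to a stronger compact
logic.

\begin{theorem}
Let $L_0$ be a logic and let $L$ be a compact logic. If every valid
implication of $L_0$ has an interpolant in $L$, then every sentence of
$L_0$ is equivalent to a first order sentence.
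\end{theorem}

\pf Let $\phi\in L_0(\tau)$. Interpolating $\phi\models\phi$, we get an
equivalent sentence $\psi\in L(\tau)$. Let $\psi'$ be a copy of $\psi$ in a
disjoint vocabulary $\{R':R\in\tau\}$. The set
\[
\{\psi,\neg\psi'\}\cup
\{\forall\bar x\,(R(\bar x)\leftrightarrow R'(\bar x)):R\in\tau\}
\]
has no model. Hence some finite subset has no model, and this says that
$\phi$ is finitary. By Lemma~\ref{spill}(ii), $L$ satisfies $(*)$ and
$\kappa(L)=\infty$. Now apply Theorem~\ref{tech}. \fin

Recall that a logic has the {\em Robinson property} if the union of two
satisfiable theories is satisfiable whenever they contain the same complete
theory in their common vocabulary. Here vocabularies with several sorts are
allowed. For extensions of first order logic by a set of Lindstr\"om
quantifiers, Makowsky and Shelah, and Mundici, proved that the Robinson
property implies compactness and interpolation
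(\cite[Chapters XVIII and XIX]{BF}; see also \cite[Section 2]{Va}). So for
these logics a single property suffices.

\begin{corollary}
If an extension of first order logic by a set of Lindstr\"om quantifiers
has the Robinson property, then all these quantifiers are first order
definable.
\end{corollary}

\rem By the results quoted in Section 1, interpolation in
Theorem~\ref{main} cannot be weakened to $\Delta$-interpolation or to the
Beth property. Given two strongly compact cardinals, compactness cannot be
weakened to countable compactness.

Relativization is needed as well. Let $\chi$ say that the size of the
universe is an infinite successor cardinal, and consider the sentences
$(\chi\wedge\phi_1)\vee(\neg\chi\wedge\phi_2)$ with $\phi_1,\phi_2$ first
order. They satisfy the compactness theorem, since a first order theory
with infinite models has models both of $\chi$ and of $\neg\chi$. Suppose
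such a sentence implies $(\chi\wedge\psi_1)\vee(\neg\chi\wedge\psi_2)$.
Then $\phi_2\models\psi_2$, and $\phi_1$ implies $\psi_1$ in all structures
with more than some fixed finite number of elements. Two applications of
Craig's theorem give an interpolant of the same form.

\section{Cardinality Quantifiers}

\pf (of Theorem~\ref{card}) If $L$ does not detect $\aleph_0$ then it
satisfies $(*)$. Apply Theorem~\ref{tech} to each finitary sentence of $L$.
\fin

Say that $L$ has {\em many-sorted interpolation} if any two disjoint
projective classes of the same vocabulary are separated by a sentence of
$L$. This is the form of interpolation used in \cite{BF}, and it implies
the form we have been using. With it, compactness can be replaced by the
upward L\"owenheim--Skolem theorem for single sentences.

\begin{corollary}
Suppose that $L$ allows parameters and has many-sorted interpolation, and
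that all its sentences are finitary. The following are equivalent.
\begin{trivlist}
\item[(i)] Every sentence of $L$ is equivalent to a first order sentence.
\item[(ii)] Every sentence of $L$ with an infinite model has arbitrarily
large models.
\item[(iii)] There is no infinite $\kappa$ for which a sentence of $L$ says
that the universe has at least $\kappa$ elements.
\end{trivlist}
\end{corollary}

\pf That (i) implies (ii) is classical. Suppose (iii) fails for $\kappa$.
If $\kappa>\aleph_0$, the negation of the sentence violates (ii). If
$\kappa=\aleph_0$, use parameters to say that $\leq$ is a linear order in
which each set $\{y:y\leq x\}$ is finite. This sentence violates (ii).
Finally, by many-sorted interpolation any detected cardinal would violate
(iii). So (iii) gives $\kappa(L)=\infty$, and (i) follows from
Theorem~\ref{card}. \fin

\begin{corollary}
Let $L$ have interpolation.
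\begin{trivlist}
\item[(i)] If $L$ is $\lambda$-compact, where $\lambda$ is infinite, then
each finitary sentence of $L$ agrees with a first order sentence on
structures of size at most $\lambda$.
\item[(ii)] If $L$ is generated by finitely many Lindstr\"om quantifiers
and its valid sentences are recursively enumerable, then each sentence of
$L$ agrees with a first order sentence on countable structures.
\end{trivlist}
\end{corollary}

\pf For (i) combine Theorem~\ref{card} with Lemma~\ref{spill}(ii). For (ii)
it is enough to see that $L$ does not detect $\aleph_0$. Suppose $\psi$ and
$U$ show that the finite sets form a projective class. A first order
sentence $\rho$ in new symbols is true in all finite structures if and only
if $(\psi\wedge\exists x\,U(x))\to\rho^U$ is valid. This contradicts
Trakhtenbrot's theorem that such sentences $\rho$ are not recursively
enumerable. \fin

\rem The logic $L(Q_{\rm Of})$ of \cite{MeSh} has a sentence $\phi$ saying
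that an ordered field is rigid. It holds in the real algebraic numbers and
fails in some countable real closed field. By Theorem~\ref{tech} the
implication $\beta_\phi\models\neg\pi$ has no interpolant in any countably
compact logic. So nothing can do for $L(Q_{\rm Of})$ what $\Laa$ does for
the cofinality logic. The same applies to the branch quantifier of
\cite{MeSh}, which is also stronger than first order logic on countable
structures.

\subsection{Stationary Logic}

The logic $\Laa$ has variables $s$ for countable subsets of the universe
and atomic formulas $x\in s$. The formula $\mathrm{aa}\,s\,\psi(s)$ says
that $\psi$ holds on a closed unbounded family of countable sets. We use
two results of \cite{BKM}: the logic $\Laa$ is countably compact, and each
of its satisfiable sentences has a model of size at most $\aleph_1$.

Examples with the same purpose as the next lemma go back to \cite{Ca} and
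\cite{MS81}. We give a short one to keep the argument complete.

\begin{lemma}
\label{graphs}
There are graphs $\Gamma_0$ and $\Gamma_1$ on $\omega_1\times\omega$ which
satisfy the same sentences of $\Laa$, such that $\Gamma_0$ has a proper
colouring with countably many colours and $\omega_1\times\{0\}$ is a clique
in $\Gamma_1$.
\end{lemma}

\pf Since $\aleph_1\leq2^{\aleph_0}$, the product space
$2^{\omega_1\times\omega}$ is separable. So there are functions
$f_m:\omega_1\times\omega\to2$, for $m<\omega$, such that every finite
partial function is extended by infinitely many of them. For $k<m$, join
$(\alpha,m)$ to $(\beta,k)$ in $\Gamma_0$ if $f_m(\beta,k)=1$. There are no
other edges, so the second coordinate is a proper colouring. To get
$\Gamma_1$, add all the edges inside $\omega_1\times\{0\}$.

Both graphs have the following extension property. Given $\alpha<\omega_1$,
a finite set $F$ of vertices and a subset $F'\se F$, there is a vertex
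$(\alpha,m)\notin F$ whose set of neighbours in $F$ is $F'$. It suffices to
take a large $m$ for which $f_m$ agrees on $F$ with the characteristic
function of $F'$.

Consider assignments, in either graph, which send set variables
$s_1,\ldots,s_k$ to sets $\delta_1\times\omega,\ldots,\delta_k\times\omega$
with $0<\delta_1<\cdots<\delta_k<\omega_1$, and individual variables to a
finite tuple $\bar a$. The {\em pattern} of the assignment records the
equalities and edges in $\bar a$, and which entries of $\bar a$ lie in
which $s_j$. We show by induction that the truth value of a formula depends
only on the pattern. In particular it does not depend on the graph.

Atomic formulas and connectives are clear. For $\exists x$, note that each
of the $k+1$ regions into which the $s_j$ divide the graph contains a set
$\{\alpha\}\times\omega$. So by the extension property, if two assignments
have the same pattern, a vertex added to one can be matched in the other.
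For $\mathrm{aa}\,s_{k+1}\,\psi$, extend each assignment by
$s_{k+1}=\delta\times\omega$. For all sufficiently large $\delta<\omega_1$
the extended assignments have one and the same pattern, so $\psi$ has one
truth value on them. These sets $\delta\times\omega$ form a closed
unbounded family. Hence that value is also the truth value of
$\mathrm{aa}\,s_{k+1}\,\psi$. \fin

\pf (of Theorem~\ref{aa}) Let $L$ be a sublogic of $\Laa$ with
interpolation. It is countably compact and its sentences are finitary. By
Lemma~\ref{spill}(ii), $\kappa(L)\geq\aleph_1$.

Suppose that $L$ detects $\aleph_1$. Take sentences $\psi_0$ and $\psi_1$
in disjoint vocabularies, with predicates $U_0$ and $U_1$, which show that
the countable sets and the uncountable sets respectively form projective
classes. Let $R$ be a new binary predicate. For $i=0,1$ let $\rho_i$ say
that $R$ is a graph, that $\emptyset\neq U_i\se Z_i$, and that
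$\psi_i^{Z_i}$ holds, where $Z_i$ is a new predicate. Let $\rho_0$ also say
that a new relation is a proper colouring of the graph by elements of
$U_0$. Let $\rho_1$ also say that $U_1$ is a clique. Then
$\rho_1\models\neg\rho_0$, and the common vocabulary is $\{R\}$.

The sentence $\psi_0$ is consistent with the statement that a new relation
linearly orders the non-empty set $U_0$ with no last element. So $\psi_0$
has a model of size at most $\aleph_1$ in which $U_0$ is countably
infinite. Likewise $\psi_1$ has a model of size $\aleph_1$ in which $U_1$
has size $\aleph_1$. Copy these models into $\omega_1\times\omega$, sending
$U_1$ onto $\omega_1\times\{0\}$. We see that $\Gamma_i$ expands to a model
of $\rho_i$. An interpolant would then be true in $\Gamma_1$ and false in
$\Gamma_0$, contrary to Lemma~\ref{graphs}.

Therefore $\kappa(L)>\aleph_1$. By Theorem~\ref{card}, each sentence $\phi$
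of $L$ agrees with some first order sentence $\rho$ on structures of size
at most $\aleph_1$. The sentence $\neg(\phi\leftrightarrow\rho)$ is
expressible in $\Laa$ and has no model of size at most $\aleph_1$. So it
has no model at all. \fin

\end{document}
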